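\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}
\usepackage[margin=3cm]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\def\RR{\mathbb{R}}
\def\eps{\varepsilon}
\def\OO{\mathcal{O}}
\def\CC{\mathcal{C}}
\def\G{\mathcal{G}}
\def\dt{\partial_t}
\def\sd{\mathsf{d}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title[The Allen-Cahn equation with degenerate mobility]{Sharp interface limits and the breakdown of robust error control for the Allen-Cahn equation with degenerate mobility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the sharp interface limit of the Allen-Cahn equation with mobility $(1-\phi^2)^m$ for every $m>0$, in all dimensions and past singularities. For initial data independent of the interface width $\eps$, the limit is mean curvature flow if $m<4/3$. For $m\ge 4/3$ it is a curvature flow with memory, in which a point resists the interface more strongly the longer ago it last changed phase. For $m>4/3$ this flow runs on the time scale $\eps^{2-3m/2}$, and its velocity is proportional to the square root of the mean curvature. For the usual $\tanh$ data the threshold drops to $m=1$. With the mobility $1-\phi^2$ such interfaces do not move on bounded time intervals, while a perturbation smaller than every power of $\eps$ restores mean curvature flow. Error estimates with constants polynomial in $1/\eps$ are therefore impossible for this mobility, even for a single sphere.
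\end{abstract}

\begin{quote}
{\small AMS-classification (2020): 35K65, 35B25, 53E10, 35D40, 65M15}
\end{quote}

\section{Introduction}

Phase field models describe the boundary between two phases as a thin layer across which an order parameter $\phi$ passes from $-1$ to $1$. The basic example is the Allen-Cahn equation \cite{AC}, which with a variable mobility $b$ reads
\begin{align}
\dt\phi&=-b(\phi)\mu,\label{eq:1}\\
\mu&=-\Delta\phi+\frac1\gamma f'(\phi).\label{eq:2}
\end{align}
It is the gradient flow, in $L^2$ with weight $1/b(\phi)$, of the energy
\[
E(\phi)=\int_\Omega\frac12|\nabla\phi|^2+\frac1\gamma f(\phi)\,dx .
\]
The potential $f$ has two wells, and $\eps=\sqrt\gamma$ is the width of the layer. A common modelling choice is to let the mobility vanish in the pure phases, $b(\phi)=(1-\phi^2)^m$, most often with $m=1$ or $m=2$.

For constant mobility the layer converges to mean curvature flow as $\eps\to0$ \cite{dMS,ESS}. The spectral estimates of \cite{dMS,Chen} lead to numerical error bounds that are robust, meaning polynomial in $1/\eps$ \cite{FP,KNS,BMO}. For a variable mobility that is bounded away from zero, the limit is again mean curvature flow, with a modified coefficient \cite{EFHPS}. In that case Brunk, Giesselmann and Luk\'a\v{c}ov\'a-Medvi\v{d}ov\'a \cite{BGL} obtained a conditional a posteriori error estimate from the Bregman distance of the entropy $\G$, $\G''=1/b$, of \cite{EG}. Its constants contain negative powers of $\min b$. Degenerate mobilities are standard test cases for numerical schemes \cite{STY,HJQ,DE}. To our knowledge, it has not been known what the equation approximates in this case, nor whether robust error control is possible.

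The aim of this paper is to answer the first question, and to answer the second in the negative for $b=1-\phi^2$. Let $V$ be the inward normal velocity and $H$ the mean curvature of the interface. The usual solvability condition for the inner expansion predicts $\sigma H=\alpha V$, with $\sigma=\int\sqrt{2f}$ and $\alpha=\int\sqrt{2f}/b$, whenever $\alpha$ is finite, that is, for $m<2$. This prediction is wrong in a large part of that range. We prove the following laws.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{llll}
initial data & exponent & time scale & limit law\\ \hline
independent of $\eps$ & $m<4/3$ & $1$ & $\sigma H=\alpha V$\\
 & $m=4/3$ & $1$ & $\sigma H=\alpha V+C_mA^{1/2}V|V|$\\
 & $m>4/3$ & $\eps^{2-3m/2}$ & $\sigma H=C_mA^{2-2/m}V|V|$\\ \hline
$\tanh(\varrho/(\sqrt2\eps))$ & $m<1$ & $1$ & $\sigma H=\alpha V$\\
 & $m\ge1$ & $1$ & $V=0$\\
 & $m=1$ & $\eps^{-1/2}$ & $\sigma H=\frac14\varrho(x)^2V^2$
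\end{tabular}
\end{center}
Here $C_m$ is explicit, and $A$ is the \emph{age} of the phase being invaded, the time since the interface last visited the point. The last line is proved for mean convex initial interfaces and all others for arbitrary ones (Theorems \ref{thm:young} and \ref{thm:mc}, Corollary \ref{cor:pin}). The laws hold for all times, in a level set sense. For $m=1$ the motion is decided by exponentially small tails of the datum, and this rules out robust error estimates (Theorem \ref{thm:error}).

The mechanism is seen in the variable $g(\phi)$, where $g=\G'$, which satisfies $\dt g(\phi)=\Delta\phi-\eps^{-2}f'(\phi)$. A phase with $1-|\phi|=w$ stores a latent heat $\ell=g(1-w)$, which is unbounded as $w\to0$ exactly when $m\ge1$. A layer entering this phase must have a corner of slope $|V|\ell$ at its leading edge. The first integral $\frac12\eps^2|\nabla\phi|^2-f(\phi)$ changes by $\eps(\sigma H-\alpha V)$ across the layer, so that formally
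\begin{equation}\label{eq:formal}
\sigma H=\alpha V+\tfrac12\eps\ell^2V|V| .
\end{equation}
Inside a phase, $w$ decays like $(\eps^2/t)^{1/m}$. For $m>1$ this makes $\eps\ell^2$ of order $\eps^{4/m-3}$ at times of order one, which explains the threshold $4/3$.

Some ingredients have precedents. That $\dt w=w\Delta w$ does not enlarge the support of $w$ is classical \cite{DPL}, and growth exponents depending on the degeneracy were computed for a vector model with infinitely many components in \cite{EB}. Flows by powers of the mean curvature were studied in \cite{Sch}. We use the half-relaxed limits and geometric barriers of \cite{BSS,BS}, the characterisation of level set flow by avoidance from \cite{Ilm}, and a treatment of vanishing gradients in the spirit of \cite{IS}. The new elements are the layer profiles with a corner, the ageing estimates, and a comparison principle for the flow with memory.

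Section \ref{sec:sol} fixes the setting and Section \ref{sec:bar} constructs the barriers. The flow with memory is introduced in Section \ref{sec:mem}, and we pass to the limit in Section \ref{sec:lim}. Section \ref{sec:err} draws the consequences for error control.

\section{Solutions and initial data}\label{sec:sol}

The following assumptions are in force throughout.
\begin{itemize}
\item[(A0)] $\Omega$ is a flat torus of dimension $d\ge2$. All balls are embedded in $\Omega$.
\item[(A1)] $\gamma=\eps^2$ with $0<\eps\le1$, and $f(s)=\frac14(1-s^2)^2$.
\item[(A2)] $b(s)=(1-s^2)^m$ with $m>0$.
\item[(A3)] $\varrho\in C(\Omega)$ is independent of $\eps$, and $\Gamma=\{\varrho=0\}$. The data $\phi_0=\phi_0^\eps$ are continuous with $\|\phi_0\|_\infty<1$. On each compact subset of $\Omega\setminus\Gamma$, the function $\sign(\varrho)\phi_0$ has a positive lower bound that is uniform for small $\eps$.
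\end{itemize}

Spatially constant solutions starting in $(-1,1)$ stay there. Hence \eqref{eq:1}--\eqref{eq:2} is uniformly parabolic on bounded time intervals and has a unique solution $\phi$, continuous up to $t=0$ and smooth for $t>0$ \cite{LSU}. Since $-\phi$ is also a solution, every statement about the positive phase has a counterpart for the negative one.

We use the comparison principle in the following form. Let $\underline\phi<1$ be continuous on a compact space-time region, with $\underline\phi\le\phi$ on its parabolic boundary. Wherever $\underline\phi>\phi$, let $\underline\phi$ be $C^1$ and piecewise $C^2$ with bounded derivatives, and let
\[
\dt\underline\phi\le b(\underline\phi)\big(\Delta\underline\phi-\eps^{-2}f'(\underline\phi)\big).
\]
Then $\underline\phi\le\phi$. This follows by examining a positive maximum of $e^{-Kt}(\underline\phi-\phi)$ for large $K$.

Let $g(s)=\int_0^s dr/b(r)$. This function is bounded if $m<1$ and equals $\operatorname{artanh}s$ if $m=1$. If $m>1$, then
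\begin{equation}\label{eq:g}
g(1-w)\sim\frac{w^{1-m}}{2^m(m-1)}\qquad(w\to0).
\end{equation}
With $p(s)=\sqrt{2f(s)}=(1-s^2)/\sqrt2$ we set
\[
\sigma=\int_{-1}^1p\,ds=\frac{2\sqrt2}3,\qquad \beta=\max\Big\{2,\frac{3m}2\Big\},\qquad \theta_*=\eps^{2-\beta}.
\]
We put $\alpha=\int_{-1}^1p/b\,ds$ if $m\le4/3$, and from now on $\alpha=0$ if $m>4/3$. Note that $\beta/m\ge3/2$.

\begin{definition}\label{def:data}
The data are \emph{young} if $\eps^{1/2}\theta_*^{-1}g(\|\phi_0\|_\infty)\to0$. In this case we set $\theta=\theta_*$, $a=\alpha$, and
\[
\Lambda(x,A)=0\quad(m<4/3),\qquad \Lambda(x,A)=\frac{(mA)^{1-1/m}}{2^{1/m}(m-1)}\quad(m\ge4/3).
\]
The data are \emph{old} if $m=1$ and there are a time scale $\theta$ and a function $\Lambda_0\in C(\Omega)$, positive outside $\Gamma$, with the following properties. Either $\theta=1$, or $\theta\to\infty$ at most like a power of $1/\eps$. The function $\eps^{1/2}\theta^{-1}g(|\phi_0|)$ is at most $\Lambda_0+o(1)$ uniformly in $\Omega$, and tends to $\Lambda_0$ locally uniformly in $\Omega\setminus\Gamma$. In this case we set $a=\lim\alpha/\theta$ and $\Lambda(x,A)=\Lambda_0(x)$.

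In both cases we define
\[
F(x,A,v)=av+\tfrac12\Lambda(x,A)^2v|v|,
\]
and for young data we omit the argument $x$.
\end{definition}

Data independent of $\eps$ are young for every $m$, and all data are young if $m<1$. For $m\ge4/3$, being young means $\eps^{-3/2}(1-\|\phi_0\|_\infty)\to\infty$. For $m=1$ the standard datum
\begin{equation}\label{eq:tanh}
\phi_0=\tanh\big(\varrho/(\sqrt2\eps)\big)
\end{equation}
is old, with $\theta=\eps^{-1/2}$ and $\Lambda_0=|\varrho|/\sqrt2$.

\section{Barriers}\label{sec:bar}

\subsection{Layer profiles}
The first lemma makes \eqref{eq:formal} rigorous. The parameter $c$ stands for $\eps$ times the outward velocity of the positive phase, and $\eta$ for $-\eps$ times its mean curvature.

\begin{lemma}\label{lem:prof}
Let $N\ge1$, and let $\eta\neq0$ be sufficiently small in terms of $m$ and $N$. Put $s_1=1-|\eta|^{4/7}$, let $s_*\in[s_1,1)$ and $\ell=g(s_*)$. Let $c$ have the sign of $\eta$, and assume
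\begin{gather}
|\eta|^N\le|c|\le N|\eta|^{\beta-1},\qquad |c|\ell\le N|\eta|^{1/2},\label{eq:size}\\
\sigma\eta\ge\alpha c+\tfrac12\ell^2c|c|+|\eta|/N.\label{eq:bal}
\end{gather}
Then there is a non-decreasing function $Q\in C^1([0,\infty))$, piecewise $C^2$, such that $Q(0)=s_-$, $Q=s_+$ on $[L,\infty)$ with $L\le C(m,N)\,|\log|\eta||$, and
\begin{equation}\label{eq:Q}
Q''+\eta Q'-f'(Q)\ge c\,Q'/b(Q).
\end{equation}
If $c<0$, then $s_-=-1$ and $s_+\in\{s_1,s_*\}$. If $c>0$, then $s_-=-s_*$ and $s_+=s_1$.
\end{lemma}

\begin{proof}
We define $Q$ by $Q'=P(Q)$, where $P$ is continuous, positive on $[s_-,s_+)$ and zero at $s_+$. With $\lambda(s)=\eta-c/b(s)$ and $Z=\frac12P^2-f$, we need
\begin{equation}\label{eq:Z}
Z'\ge-\lambda P,
\end{equation}
and $L=\int_{s_-}^{s_+}ds/P$. On $[L,\infty)$, \eqref{eq:Q} holds because $f'(s_+)<0$.

Let $M=[-s_1,s_1]$. Since $\beta-1-4m/7\ge5/21$, the bound $|c|\le N|\eta|^{\beta-1}$ alone gives, as $\eta\to0$,
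\begin{equation}\label{eq:M}
\begin{gathered}
\max_M|\lambda|\le C|\eta|^{5/21},\qquad |c|g(s_1)+\int_M|\lambda|=o(|\eta|^{1/2}),\\
\int_M\frac{|c|p}b=\alpha|c|+o(|\eta|).
\end{gathered}
\end{equation}
For the last relation, note that the integral is $O(|\eta|^{\beta-1}|\log|\eta||)$ if $4/3<m\le2$, and $O(|\eta|^{5/21+8/7})$ if $m>2$. We construct $P$ from the top downwards.

\emph{Upper zone.} Suppose that $c<0$ and $\ell^2c^2\ge|\eta|/N$, which forces $m\ge1$. We take $s_+=s_*$ and set, on $[s_1,s_*]$,
\[
\Pi(s)=\int_s^{s_*}\lambda,\qquad P^2=\Pi^2+f-f(s_*).
\]
The function $\Pi$ is concave, with $\Pi(s_*)=0$ and $\Pi(s_1)=|c|\ell+o(|\eta|^{1/2})>0$. So $\Pi\ge0$ and $0\le P-\Pi\le p$. Since $\lambda\ge-|\eta|$ and $-f'\ge p$ here,
\[
Z'+\lambda P=\lambda(P-\Pi)-\tfrac12f'\ge0 .
\]
Moreover, $Z(s_1)=\frac12\ell^2c^2+o(|\eta|)$.

To bound the width, write $w=1-s$ and $w_*=1-s_*$. For $w\le2w_*$ we have $P^2\ge w_*(w-w_*)/C$, and this range contributes $O(1)$ to $L$. For $w\ge2w_*$ we have $P\ge w/C$ and, because $m\ge1$, also $P\ge\Pi\ge|c|/C-w$. Thus $P\ge(w+|c|)/C$, and this range contributes $O(|\log|c||)=O(|\log|\eta||)$.

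In all other cases we take $s_+=s_1$ and $P(s_1)=0$, so that $Z(s_1)=o(|\eta|)$.

\emph{Middle zone.} On $M$ we set
\[
Z(s)=Z(s_1)+\int_s^{s_1}\big(\lambda p-K|\eta|^{1/2}|\lambda|\big).
\]
By \eqref{eq:size} and \eqref{eq:M}, we can fix $K=K(m,N)$ such that $2|Z|\le K^2|\eta|$ for small $\eta$. Also $Z(-s_1)=Z(s_1)+\sigma\eta-\alpha c+o(|\eta|)$. With $c_+=\max\{c,0\}$, \eqref{eq:bal} gives in every case
\begin{equation}\label{eq:Zend}
Z(-s_1)\ge\tfrac12\ell^2c_+^2+|\eta|/(3N).
\end{equation}
Since $p\ge|\eta|^{4/7}/C$ on $M$, we have $|Z'|\le C|\eta|^{5/21-1/14}p=o(p)$. For $\frac12\le|s|\le s_1$, the derivative of $f+Z$ therefore has the sign of $f'$ and modulus at least $p/2$. It follows that $f+Z>0$ on $[-s_1,s_1)$, and that $P=\sqrt{2(f+Z)}$ satisfies $\int_Mds/P=O(|\log|\eta||)$. Finally, $|P-p|\le\sqrt{2|Z|}\le K|\eta|^{1/2}$, which gives \eqref{eq:Z}.

\emph{Lower zone.} On $[s_-,-s_1]$ we set $\lambda_-=\max\{-\lambda,0\}$ and
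\[
\Pi(s)=\sqrt{2Z(-s_1)}-(1+\delta)\int_s^{-s_1}\lambda_-,\qquad P^2=p^2+\Pi^2.
\]
The integral is at most $c_+\ell+|\eta|$. By \eqref{eq:size} and \eqref{eq:Zend}, we have $\Pi\ge\delta|\eta|^{1/2}$ for a small $\delta=\delta(N)$. As $p=O(|\eta|^{4/7})$, this implies $P\le(1+\delta)\Pi$. Hence $Z'=(1+\delta)\lambda_-\Pi\ge-\lambda P$. This zone contributes $o(1)$ to $L$.
\end{proof}

We write $\partial_p\CC$ for the parabolic boundary of a cylinder $\CC$.

\begin{lemma}\label{lem:front}
Let $Q$ be as in Lemma \ref{lem:prof}, and let $\CC=\overline B\times[t_1,t_2]$, where $B$ is a ball or $\Omega$. Let $\psi\in C(\CC)$ be smooth near $\{0\le\psi\le\eps L\}$ and satisfy there
\[
|\nabla\psi|=1,\qquad\eps\dt\psi\le c,\qquad\eps\Delta\psi\ge\eta .
\]
If $\phi\ge s_-$ in $\CC$ and $\phi\ge s_+$ on $\partial_p\CC\cap\{\psi>0\}$, then $\phi\ge s_+$ in $\{\psi\ge\eps L\}$.
\end{lemma}

\begin{proof}
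By \eqref{eq:Q} and $Q'\ge0$, the function $Q(\psi/\eps)$ is a subsolution in $\{\psi>0\}$. It lies below $\phi$ on the parabolic boundary of this set.
\end{proof}

\subsection{The bulk phases}
The function $w=1-\phi$ satisfies
\begin{equation}\label{eq:w}
\dt w=w^m(2-w)^m\big(\Delta w-\eps^{-2}w(1-w)(2-w)\big).
\end{equation}
For $\omega_0\in(0,1]$ and $k>0$, let
\[
\omega_k(t)=\big(\omega_0^{-m}+mk\,\eps^{-2}(t-t_1)\big)^{-1/m},
\]
which solves $\omega_k'=-k\eps^{-2}\omega_k^{m+1}$. In this subsection balls are centred at the origin.

\begin{lemma}\label{lem:bulk}
Let $r\ge\eps$.
\begin{itemize}
\item[(a)] Suppose that $w\le\kappa<1$ in $\overline B_r\times[t_1,t_2]$ and $w(t_1)\le\omega_0$ in $B_r$. Then, in this cylinder,
\[
w\le\omega_k(t)+e^{-c_\kappa(r-|x|)/\eps},\qquad k=(1-\kappa)(2-\kappa)^{m+1},
\]
where $c_\kappa>0$ depends only on $\kappa$ and $d$.
\item[(b)] Suppose that $w(t_1)\ge\omega_0$ in $B_r$. Let $\zeta$ be the first Dirichlet eigenfunction of $B_r$, with eigenvalue $\lambda_r$ and $\zeta(0)=1$. Then $w\ge\omega_k(t)\zeta(x)$ in $B_r$ for $t\ge t_1$, where $k=2^m(2+\lambda_r\eps^2)$.
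\end{itemize}
\end{lemma}

\begin{proof}
(a) For small $c_\kappa$, the function $e=\exp(-c_\kappa(r^2-|x|^2)/(r\eps))$ satisfies $\Delta e\le(1-\kappa)\eps^{-2}e$, and $e=1$ on $\partial B_r$. Where $\omega_k+e\le\kappa$, the right-hand side of \eqref{eq:w} for $\omega_k+e$ is at most $-k\eps^{-2}\omega_k^{m+1}$. So $\omega_k+e$ is an upper barrier.

(b) The right-hand side of \eqref{eq:w} for $\omega_k\zeta$ is at least $-(2\omega_k)^m(\lambda_r+2\eps^{-2})\omega_k\zeta=\omega_k'\zeta$.
\end{proof}

The next lemma says how long a phase survives in a ball. In part (a) the phase has to build up its latent heat while it is being invaded, which requires an iteration over time scales.

\begin{lemma}\label{lem:pers}
Let $r>0$ be fixed and $\eps$ sufficiently small.
\begin{itemize}
\item[(a)] If $\phi(t_0)\ge\delta>0$ in $B_r$, then $\phi\ge\delta/2$ in $B_{r/2}$ for $0\le t-t_0\le c_0r^\beta\theta_*$. The constant $c_0>0$ depends only on $\delta$, $m$ and $d$.
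\item[(b)] Let $\Lambda'>0$ and $\theta_*\le\theta\le\eps^{-N}$. If $g(\phi(t_0))\ge\Lambda'\theta\eps^{-1/2}$ in $B_r$, then $\phi\ge\frac12$ in $B_{r/2}$ for $0\le t-t_0\le\Lambda'r^{3/2}\theta/(16\sqrt d)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that the initial time is $0$.

(b) Take $\ell=\Lambda'\theta\eps^{-1/2}$, $\eta=-4d\eps/r$ and $c=-2|\eta|^{1/2}/\ell$. Then \eqref{eq:size} and \eqref{eq:bal} hold with a suitable $N$, and $g(s_1)\le\ell$ by \eqref{eq:M}. Apply Lemma \ref{lem:front} with $\psi=r-|x|-|c|t/\eps$. In the stated time interval, $|c|t/\eps\le r/4$.

(a) Since $b\le1$, $|f''|\le2$ on $[-1,1]$ and $f'(\delta)\le0$, the function
\[
\delta-2\exp\big(Ct/\eps^2-(r^2-|x|^2)/\eps\big)
\]
is a lower barrier in $B_r$ for large $C$. Hence $\phi\ge\delta/2$ in $B_{7r/8}$ for $t\le\eps^{3/2}$. For $j\ge1$ put
\[
t_j=2^{j-1}\eps^{3/2},\qquad\eta_j=(\eps^2/t_j)^{1/\beta},\qquad w_j=K_1\eta_j^{\beta/m}.
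\]
All $\eta_j$ are at most $\eps^{1/(2\beta)}$. By Lemma \ref{lem:bulk}(a), $w(t_1)\le w_1$ in the ball of radius $r_1=3r/4$ if $K_1=K_1(\delta,m)$ is large.

Suppose that $w(t_j)\le w_j$ in $B_{r_j}$. We use Lemma \ref{lem:prof} with
\[
\eta=-\eta_j,\qquad c=-K_2\eta_j^{\beta-1},\qquad s_*=1-w_j .
\]
Here $s_*\ge s_1$ because $\beta/m\ge3/2$. If $m\le4/3$, then $|c|\ell\le C\eta_j^{1/2}$, and \eqref{eq:bal} holds once $\alpha K_2\ge2$. If $m>4/3$, then $|c|\ell$ is comparable to $K_2\eta_j^{1/2}$ by \eqref{eq:g}, so \eqref{eq:bal} again holds for large $K_2$. The constants $K_2$ and $N$ do not depend on $j$, $r$ or $\eps$.

Note that $|c|t_j/\eps=K_2\eps/\eta_j$ and $\eps L\le\eps/\eta_j$. Lemma \ref{lem:front} with $\psi=r_j-|x|-|c|(t-t_j)/\eps$ shows that $\phi\ge\frac12$ in the ball of radius $r_j-(K_2+1)\eps/\eta_j$ during $[t_j,t_{j+1}]$. If $K_1$ is large, Lemma \ref{lem:bulk}(a) with $\kappa=\frac12$ then gives $w(t_{j+1})\le w_{j+1}$ in the ball of radius
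\[
r_{j+1}=r_j-(K_2+2)\eps/\eta_j .
\]
This step is valid as long as $r_{j+1}\ge r/2$ and $\eps/\eta_j\le r/(2d)$, which ensures $\eps\Delta\psi\ge\eta$ in the layer. The numbers $\eps/\eta_j=(t_j/\theta_*)^{1/\beta}$ grow geometrically. Both conditions therefore hold while $t_j\le c_0r^\beta\theta_*$, provided that $c_0$ is small.
\end{proof}

\section{Curvature flow with memory}\label{sec:mem}

In this section $F=F(A,v)$ is the function that belongs to young data. It is odd in $v$, strictly increasing in $v$ if $A>0$, and $|F|$ is non-decreasing in $A$. We write $z=(x,\tau)$ for points of $\Omega\times[0,\infty)$, and $O(\tau)$ for the time slices of a set $O$.

Let $O\subset\Omega\times[0,\infty)$ be relatively open, and let $z_0=(x_0,\tau_0)\notin O$ with $\tau_0>0$. A smooth function $\psi$ \emph{tests} $O$ at $z_0$ if $\psi(z_0)=0$, $\nabla\psi(z_0)\ne0$, and $\{\psi>0\}\subset O$ near $z_0$. We then put
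\[
v=\frac{\partial_\tau\psi}{|\nabla\psi|}(z_0),\qquad h=\Div\frac{\nabla\psi}{|\nabla\psi|}(z_0).
\]
Thus $v$ is the outward velocity of $\{\psi>0\}$ and $-h$ is its mean curvature. With the convention $\sup\emptyset=0$, the \emph{age} of the invaded phase is
\[
A=\begin{cases}
\tau_0-\sup\{\tau<\tau_0:(x_0,\tau)\in O\}&\text{if }v\ge0,\\
\tau_0-\sup\{\tau<\tau_0:(x_0,\tau)\notin O\}&\text{if }v<0.
\end{cases}
\]
If $v<0$, then $A>0$.

\begin{definition}\label{def:super}
A relatively open set $O$ is a \emph{superflow} if the following conditions hold.
\begin{itemize}
\item[(S1)] There is $c_0>0$ such that $\overline B_r(x)\subset O(\tau)$, with $\tau>0$ and $r\le c_0$, implies $\{x\}\times[\tau,\tau+c_0r^\beta]\subset O$.
\item[(S2)] Whenever $\psi$ tests $O$, we have $\sigma h\le F(A,v)$.
\end{itemize}
\end{definition}

Condition (S2) says that $O$ grows at least as fast as the law $\sigma h=F(A,v)$ prescribes. Condition (S1) excludes the nucleation of holes. The complements of two superflows avoid each other:

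\begin{lemma}\label{lem:avoid}
If $O_1,O_2$ are superflows and $O_1(0)\cup O_2(0)=\Omega$, then $O_1\cup O_2=\Omega\times[0,\infty)$.
\end{lemma}

\begin{proof}
Suppose that the closed complements $E_1,E_2$ intersect at some time $T$. Fix an even integer $k>\beta$ and minimise
\[
\Phi(x,t,y,s)=|x-y|^k+(t-s)^2+\delta(t+s)
\]
over $E_1\times E_2$. The minimum is at most $2\delta T$, and it is attained at points $z_1=(x_0,t_0)$ and $z_2=(y_0,s_0)$. These are close to each other for small $\delta$. Since $E_1(0)\cap E_2(0)=\emptyset$, we can fix $\delta$ so that $t_0,s_0>0$. By symmetry we assume $t_0\ge s_0$, so that $\dt\Phi>0$ at the minimum.

The set $O_1$ contains $\{\Phi(\cdot,z_2)<\min\Phi\}$. If $x_0=y_0$, it thus contains $\overline B_r(x_0)\times\{t_0-Cr^k\}$ for all small $r$, and (S1) gives the contradiction $z_1\in O_1$. Hence $q:=|\nabla_x\Phi|=|\nabla_y\Phi|>0$ at the minimum. The velocities $v_1=-\dt\Phi/q$ and $v_2=-\partial_s\Phi/q$ satisfy
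\begin{equation}\label{eq:vel}
v_1<0,\qquad v_1+v_2=-2\delta/q<0 .
\end{equation}

\emph{The ages are ordered.} Let $A_1=t_0-\sup\{t<t_0:(x_0,t)\in E_1\}$, which is positive. If $A_1<s_0$, then $(x_0,t_0-A_1)\in E_1$. By minimality, $(y_0,s_0-A_1)\in O_2$. Consequently, for tests of $O_2$ with $v\ge0$ at points tending to $z_2$, the age is at most $A_1+o(1)$. If $A_1\ge s_0$, the same bound is trivial. For tests with $v<0$ we have $F\le0$. So all tests of $O_2$ at points tending to $z_2$ satisfy
\begin{equation}\label{eq:O2}
\sigma h\le F\big(A_1+o(1),\max\{v,0\}\big).
\end{equation}

The age in $O_1$ need not be bounded below near $z_1$, so we modify $E_1$. Choose $r<A_1$ so small that $\dt\Phi(z,z')>0$ for $z\in\CC=\overline B_r(x_0)\times[t_0-r,t_0+r]$ and $z'$ near $z_2$. Set
\[
\tilde E_1=\{(x,t)\in\CC:(x,t')\in E_1\text{ for some }t'\in[t_0-r,t]\}.
\]
This set is compact, and $(z_1,z_2)$ is a local minimum of $\Phi$ on $\tilde E_1\times E_2$. Let $\psi$ test the complement of $\tilde E_1$ at a point $(x,t)$ near $z_1$, with $v<0$. The points just below $(x,t)$ are not in $\tilde E_1$. Hence $(x,t)\in E_1$ and $\{x\}\times[t_0-r,t)\subset O_1$, and $\psi$ also tests $O_1$. Moreover, the open set $O_1$ contains $\{x_0\}\times[t_0-A',t_0-r]$ for every $A'\in(r,A_1)$. So, as $(x,t)\to z_1$, the age is at least $A_1-o(1)$, and
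\begin{equation}\label{eq:O1}
\sigma h\le F\big(A_1-o(1),v\big).
\end{equation}

\emph{Second order information.} We apply the theorem on sums \cite[Theorem 3.2]{CIL} to the zero functions on the locally compact sets $\tilde E_1$ and $E_2$. It yields symmetric matrices $X_1,X_2$ such that $(D_{z_i}\Phi,X_i)$ is a limit of second order superjets of the zero function, relative to the respective set, at points tending to $z_i$. Since $D^2\Phi$ annihilates the vectors $(\xi,\xi)$, it also gives $X_1+X_2\le0$.

Each superjet provides a quadratic test function, namely the negative of its Taylor polynomial after adding a small multiple of the identity to the matrix. Along these tests, $v\to v_i$ and $h\to h_i=-\tr_\perp X_i/q$. Here $\tr_\perp$ is the trace over the spatial directions orthogonal to $x_0-y_0$. Thus $h_1+h_2\ge0$. But \eqref{eq:vel}--\eqref{eq:O1} give
\[
\sigma(h_1+h_2)\le F(A_1,v_1)+F(A_1,\max\{v_2,0\})<0,
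\]
a contradiction.
\end{proof}

\section{The sharp interface limit}\label{sec:lim}

\subsection{The limit phases}
Let the data be young or old, and rescale time by $t=\theta\tau$. We define the disjoint, relatively open sets
\[
\OO^\pm=\Big\{z\in\Omega\times[0,\infty):\liminf_{\eps\to0,\ (x,\tau)\to z}\pm\phi(x,\theta\tau)>0\Big\}
\]
and the lower semicontinuous function
\[
\underline\ell(z)=\liminf_{\eps\to0,\ (x,\tau)\to z}\eps^{1/2}\theta^{-1}g(\phi(x,\theta\tau)).
\]
By Lemma \ref{lem:pers}, $\{\pm\varrho>0\}\subset\OO^\pm(0)$. By Lemma \ref{lem:bulk}(a) and $\eps^2/\theta\le\eps^\beta\le\eps^{3m/2}$,
\begin{equation}\label{eq:relax}
1\mp\phi\le C\eps^{3/2}\quad\text{on compact subsets of }\OO^\pm\cap\{\tau>0\}.
\end{equation}
The latent heat is determined by the age:

\begin{lemma}\label{lem:heat}
Let $z_0=(x_0,\tau_0)$ and $0<A\le\tau_0$.
\begin{itemize}
\item[(i)] If $A=\tau_0$ or $(x_0,\tau_0-A)\in\OO^+$, then $\underline\ell(z_0)\ge-\Lambda(x_0,A)$.
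\item[(ii)] Suppose that $\{x_0\}\times[\tau_0-A,\tau_0]\subset\OO^+$. For old data, suppose also that $A=\tau_0$ and $\varrho(x_0)>0$. Then $\underline\ell(z_0)\ge\Lambda(x_0,A)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Apply Lemma \ref{lem:bulk}(b) to $-\phi$ on a small ball $B_r(x_0)$. For young data we start at $\tau_0-A$, with $\omega_0=1-\|\phi_0\|_\infty$ in the first case and $\omega_0=1$ in the second. If $m\ge4/3$, then as $\eps\to0$ and $(x,\tau)\to z_0$,
\[
1+\phi\ge(1-o(1))\,\eps^{3/2}(m2^{m+1}A)^{-1/m},
\]
and \eqref{eq:g} gives the claim. If $m<4/3$, then $1+\phi\ge\min\{\omega_0,\eps^{2/m}\}/C$ near $z_0$, and $\eps^{1/2}g(1-\eps^{2/m})\to0$. So $\underline\ell(z_0)\ge0$. For old data we start at time $0$ and find $g(-\phi)\le\max_{\overline B_r(x_0)}g(|\phi_0|)+C|\log\eps|$ near $z_0$. Then we let $r\to0$.

(ii) For young data with $m<4/3$ there is nothing to prove. For $m\ge4/3$ and any $A'<A$, \eqref{eq:relax} allows us to use Lemma \ref{lem:bulk}(a) from time $\tau_0-A'$ with arbitrarily small $\kappa$. As $\kappa\to0$ we have $k\to2^{m+1}$, and \eqref{eq:g} gives $\underline\ell(z_0)\ge\Lambda(A')$.

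For old data let $0<\Lambda'<\Lambda_0(x_0)$ and $\ell=\Lambda'\theta\eps^{-1/2}$. On a small ball $B_{2r}(x_0)$ we have $w(0)\le2e^{-2\ell}$. Lemma \ref{lem:bulk}(a) gives $w\le\exp(-\eps^{-1/4})$ in $\overline B_r(x_0)$ for $\tau\le\tau_0+r$, if $r$ is small. Take $\chi\in C_c^\infty(B_r(x_0);[0,1])$ with $\chi=1$ near $x_0$, and set
\[
\overline w=2\exp\big(t/\theta-(1-\chi)\eps^{-1/4}-2\ell\chi\big).
\]
Then $\overline w\ge w$ on the parabolic boundary, and $\overline w\le C\exp(-\eps^{-1/4})$. For $\overline w$, the right-hand side of \eqref{eq:w} is at most $C\ell^2\overline w^2\le\overline w/\theta$, because $\ell$ and $\theta$ grow at most polynomially. Hence $w\le\overline w$, and $g(\phi)\ge\ell-C$ near $z_0$.
\end{proof}

Next we restate Lemma \ref{lem:front} in the limit.

\begin{lemma}\label{lem:limfront}
Let $\CC=\overline B\times[\tau_1,\tau_2]$ with $\tau_1>0$, where $B$ is a ball or $\Omega$. Let $vh>0$ and $\Lambda'\ge0$ satisfy $\sigma h>av+\frac12\Lambda'^2v|v|$. Let $\psi\in C(\CC)$ be smooth near $\{\psi=0\}$, and satisfy there $|\nabla\psi|=1$, $\partial_\tau\psi\le v$ and $\Delta\psi\ge h$. Assume that $K=\partial_p\CC\cap\{\psi\ge0\}$ is contained in $\OO^+$, and that one of the following holds:
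\begin{itemize}
\item $v>0$, $\Lambda'>0$, and $\underline\ell>-\Lambda'$ in $\CC$;
\item $v<0$, and either $\Lambda'=0$ or $\underline\ell>\Lambda'$ on $K$.
\end{itemize}
Then all interior points of $\CC$ with $\psi>0$ belong to $\OO^+$.
\end{lemma}

\begin{proof}
Take $\eta=\eps h$ and $c=\eps v/\theta$. Then $|c|\le C|\eta|^{\beta-1}$, and $g(s_1)=o(\theta\eps^{-1/2})$ by \eqref{eq:M}. If $v>0$, let $s_*=\max\{s_1,\max_\CC(-\phi)\}$, so that $\ell\le\Lambda'\theta\eps^{-1/2}$ for small $\eps$. If $v<0$, let $s_*=s_1$ when $\Lambda'=0$, and otherwise define $s_*$ by $g(s_*)=\Lambda'\theta\eps^{-1/2}$. In every case \eqref{eq:size} and \eqref{eq:bal} hold for some $N$ and all small $\eps$. By \eqref{eq:relax} and the assumptions, $\phi\ge s_-$ in $\CC$ and $\phi\ge s_+$ on $K$. Lemma \ref{lem:front} applies, and $\eps L\to0$.
\end{proof}

\begin{lemma}\label{lem:super}
For young data, $\OO^+$ and $\OO^-$ are superflows. For old data, a test of $\OO^+$ at $z_0$ satisfies $\sigma h\le F(x_0,A,v)$ if $v\ge0$, and also if $v<0$, $\varrho(x_0)>0$ and $\{x_0\}\times[0,\tau_0)\subset\OO^+$. The corresponding statement holds for $\OO^-$.
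\end{lemma}

\begin{proof}
For young data, (S1) follows from \eqref{eq:relax} and Lemma \ref{lem:pers}(a) with $\delta=\frac12$.

Let $\psi$ test $\OO^+$ at $z_0$, and suppose that $\sigma h>F(x_0,A,v)$. After subtracting $|z-z_0|^4$, we have $\{\psi\ge0\}\setminus\{z_0\}\subset\OO^+$ near $z_0$. We then replace $\psi$ by the signed spatial distance to its zero set. This function is smooth near $z_0$, with $\partial_\tau\psi(z_0)=v$ and $\Delta\psi(z_0)=h$. Let $\CC=\overline B_r(x_0)\times[\tau_0-r,\tau_0+r]$ with small $r$. Then $K=\partial_p\CC\cap\{\psi\ge0\}$ is a compact subset of $\OO^+$.

If $v\ge0$, then $h>0$. Choose $v'>v$, $h'\in(0,h)$ and $\Lambda'>\Lambda(x_0,A)$ such that
\begin{equation}\label{eq:strict}
\sigma h'>av'+\tfrac12\Lambda'^2v'|v'|.
\end{equation}
By Lemma \ref{lem:heat}(i) and the definition of $A$, we have $\underline\ell>-\Lambda'$ in $\CC$ for small $r$.

If $v<0$, then $F(x_0,A,v)<0$. So \eqref{eq:strict} can be achieved with $v'\in(v,0)$ and $h'<\min\{h,0\}$. We take $\Lambda'=0$ if $\Lambda\equiv0$, and $0<\Lambda'<\Lambda(x_0,A)$ otherwise. Fix $A'<A$ close to $A$, or $A'=\tau_0$ for old data. We have $\{x_0\}\times[\tau_0-A',\tau_0)\subset\OO^+$, and $\psi$ decreases in time near $z_0$. For small $r$, every $(x,\tau)\in K$ therefore satisfies $\{x\}\times[\tau_0-A',\tau]\subset\OO^+$. If $\Lambda'>0$, Lemma \ref{lem:heat}(ii) gives $\underline\ell>\Lambda'$ on $K$.

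In both cases these conditions on $K$ are open, so they persist when $\psi$ is replaced by $\psi+\delta$ with small $\delta>0$. Lemma \ref{lem:limfront}, applied with $v'$ and $h'$, gives the contradiction $z_0\in\OO^+$.
\end{proof}

\subsection{Arbitrary interfaces}
We can now prove the main result.

\begin{theorem}\label{thm:young}
Let $m>0$ and let {\rm(A0)--(A3)} hold.
\begin{itemize}
\item[(i)] There is exactly one function $U$ on $\Omega\times[0,\infty)$ such that, for every $s\in\RR$ and every superflow $O$,
\begin{equation}\label{eq:U}
\begin{aligned}
\{\varrho\ge s\}\subset O(0)\ &\Longrightarrow\ \{U\ge s\}\subset O,\\
\{\varrho\le s\}\subset O(0)\ &\Longrightarrow\ \{U\le s\}\subset O .
\end{aligned}
\end{equation}
This function, the level set solution of $\sigma h=F(A,v)$, is continuous, and $U(\cdot,0)=\varrho$.
\item[(ii)] If the data are young, in particular if they do not depend on $\eps$, then as $\eps\to0$,
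\[
\phi(x,\eps^{2-\beta}\tau)\to\pm1\quad\text{locally uniformly in }\{\pm U>0,\ \tau>0\}.
\]
\item[(iii)] If $m<4/3$, then $U$ is the viscosity solution of the level set equation of mean curvature flow, $\alpha\,\partial_\tau U=\sigma|\nabla U|\Div(\nabla U/|\nabla U|)$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Let $\OO_s^\pm$ be the limit phases for the young data $\frac12\tanh(\varrho-s)$. They are superflows by Lemma \ref{lem:super}. For $s'<s$, Lemma \ref{lem:avoid} shows that $\OO^+_{s'}\cup\OO_s^-=\Omega\times[0,\infty)$. Define $U(z)=\sup\{s:z\in\OO_s^+\}$, which takes values in $[\min\varrho,\max\varrho]$. Since $\OO_s^+$ and $\OO_s^-$ are disjoint, we obtain
\[
\{U>s\}\subset\OO_s^+\subset\{U\ge s\},\qquad\{U<s\}\subset\OO_s^-\subset\{U\le s\}.
\]
Thus $\{U>s\}=\bigcup_{s'>s}\OO^+_{s'}$ and $\{U<s\}=\bigcup_{s'<s}\OO^-_{s'}$ are open. So $U$ is continuous, and $U(\cdot,0)=\varrho$.

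If $\{\varrho\ge s\}\subset O(0)$, then $\{\varrho\ge s'\}\subset O(0)$ for some $s'<s$. By Lemma \ref{lem:avoid}, $O$ contains the complement of $\OO_{s'}^-$, and hence $\{U\ge s\}$. The second implication is symmetric. If $U'$ also satisfies \eqref{eq:U}, then the choice $O=\OO^+_{s'}$ with $s'<s$ gives $U\ge U'$, and the choice $O=\OO^-_{s'}$ with $s'>s$ gives $U\le U'$.

(ii) The superflow $\OO^+$ satisfies $\{\varrho\ge s\}\subset\OO^+(0)$ for every $s>0$. Hence $\{U>0\}\subset\OO^+$, and likewise $\{U<0\}\subset\OO^-$. Now use \eqref{eq:relax}.

(iii) Let $\tilde U$ be the viscosity solution with datum $\varrho$ \cite{CGG,ES}. The indicator functions of $\{\tilde U>s\}$ and $\{\tilde U<s\}$ are viscosity supersolutions \cite{BSS}, which gives (S2) with $F=\alpha v$. Comparison with shrinking spheres gives (S1). Inserting these superflows in \eqref{eq:U} yields $\tilde U=U$.
\end{proof}

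As for mean curvature flow, the theorem makes no claim on $\{U=0\}$. The sets $\{U=s\}$ have measure zero for all but countably many $s$.

\begin{corollary}\label{cor:pin}
Suppose that $m>4/3$, or that $\eps^{1/2}g(|\phi_0|)\to\infty$ locally uniformly in $\Omega\setminus\Gamma$. Then $\phi(x,t)\to\sign\varrho(x)$ locally uniformly in $(\Omega\setminus\Gamma)\times(0,\infty)$. In particular, the data \eqref{eq:tanh} lead to mean curvature flow if $m<1$, and to a motionless interface if $m\ge1$.
\end{corollary}

\begin{proof}
If $m>4/3$, then $\theta_*\to\infty$ and we use Lemma \ref{lem:pers}(a). Otherwise we use Lemma \ref{lem:pers}(b) with $\theta=1$ and arbitrarily large $\Lambda'$. Lemma \ref{lem:bulk}(a) then gives the convergence. The data \eqref{eq:tanh} are young if $m<1$, and they satisfy $g(|\phi_0|)\ge|\varrho|/(\sqrt2\eps)$ if $m\ge1$.
\end{proof}

\subsection{Mean convex interfaces}
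Now let $D=\{\varrho>0\}$ have a smooth boundary $\partial D=\Gamma$ of positive mean curvature, and let $\overline D$ be contained in a ball $B$. The interface should then visit each $x\in D$ once, at a time $u(x)$ that solves
\begin{equation}\label{eq:arr}
-\sigma\Div\frac{\nabla u}{|\nabla u|}=F\Big(x,u,\frac1{|\nabla u|}\Big)\ \text{ in }D,\qquad u=0\ \text{ on }\Gamma .
\end{equation}
Viscosity sub- and supersolutions of \eqref{eq:arr} are required to be bounded, positive in $D$ and zero on $\Gamma$. The usual inequalities are imposed for test functions with non-zero gradient. In addition, a supersolution may not be touched from below at any $x_0\in D$ by a function $\mathrm{const}-C|x-x_0|^4$.

\begin{theorem}\label{thm:mc}
Let $D$ be as above and let the data be young or old. Then \eqref{eq:arr} has exactly one viscosity solution $u\in C(\overline D)$. With $u=0$ outside $D$,
\[
\phi(x,\theta\tau)\to\sign(u(x)-\tau)\quad\text{locally uniformly in }\{\tau>0,\ \tau\ne u(x)\}.
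\]
\end{theorem}

\begin{proof}
\emph{Step 1: confinement and extinction.} Let $\sd$ be the signed distance to $\Gamma$, positive in $D$. In coordinates on $B$, fix $x_1\in\RR^d\setminus\overline B$ and set $R_1=\max_{\overline B}|x-x_1|$. Choose $\delta_0>0$ and $0<h\le(d-1)/R_1$ such that $\sd$ is smooth and $-\Delta\sd\ge h$ in $\{|\sd|\le2\delta_0\}$. Given $T$, let $\Lambda'=1+\max_x\Lambda(x,T)$, and let $v$ be a small fixed multiple of $1/\Lambda'$ with $\sigma h>av+\frac12\Lambda'^2v^2$. Since $\Lambda'=o(T)$, we can fix $T$ such that $v(T-2)>R_1$.

We apply Lemma \ref{lem:limfront} twice to $-\phi$. Its condition on the latent heat holds by Lemma \ref{lem:heat}(i). First take $\CC=\Omega\times[\tau_1,T]$ and
\[
\psi=-\sd-\delta+\delta_0\big(1-e^{-v(\tau-\tau_1)/\delta_0}\big),\qquad0<\delta<\delta_0 .
\]
For small $\tau_1$ we have $K\subset\OO^-$. Letting $\tau_1\to0$ and then $\delta\to0$, we find $(\Omega\setminus D)\times(0,T)\subset\OO^-$. Next take $\CC=\overline B\times[1,T-\frac12]$ and $\psi=|x-x_1|-R_1+v(\tau-1)$. This gives $\OO^-(T-1)=\Omega$. By comparison with a constant, $\OO^-(\tau)=\Omega$ at all later times.

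\emph{Step 2: first and last exit times.} For $x\in\overline D$ let
\[
u_*(x)=\min\{\tau:(x,\tau)\notin\OO^+\},\qquad u^*(x)=\max\{\tau:(x,\tau)\notin\OO^-\}.
\]
These functions are lower and upper semicontinuous, respectively, and $u_*\le u^*\le T$. They are positive in $D$ and vanish on $\Gamma$.

If $\varphi$ touches $u^*$ from above with $\nabla\varphi\ne0$, then $\tau-\varphi$ tests $\OO^-$ with $v=1/|\nabla\varphi|$ and $A\le u^*$. If $\varphi$ touches $u_*$ from below, then $\varphi-\tau$ tests $\OO^+$ with $v=-1/|\nabla\varphi|$ and $A=u_*$. By Lemma \ref{lem:super}, $u^*$ satisfies the subsolution inequality and $u_*$ the supersolution inequality.

Suppose that $u_*\ge\tau_0-C|x-x_0|^4$ near $x_0\in D$, where $\tau_0=u_*(x_0)$. Then $\overline B_r(x_0)\times[0,\tau_0-2Cr^4]\subset\OO^+$ for small $r$. The positive phase survives near $x_0$ for a further time $c_0r^2$, with $c_0$ independent of $r$. This follows from Lemma \ref{lem:pers}(a) if $\Lambda\equiv0$, and from Lemmas \ref{lem:heat}(ii) and \ref{lem:pers}(b) otherwise. Thus $(x_0,\tau_0)\in\OO^+$, a contradiction. So $u_*$ is a supersolution.

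\emph{Step 3: comparison.} Write $\Lambda(x,A)=\Lambda_1(x)A^\nu$ with $\nu\in[0,1)$. In terms of $\tilde u=u^{1-\nu}/(1-\nu)$, equation \eqref{eq:arr} reads
\[
-\sigma\tr_\perp D^2\tilde u=\tilde a(\tilde u)+\frac{\Lambda_1(x)^2}{2|\nabla\tilde u|}.
\]
Here $\tr_\perp$ is the trace orthogonal to $\nabla\tilde u$, and $\tilde a(\tilde u)=au^{-\nu}$ is non-increasing. Let $\tilde u_1$ be a subsolution and $\tilde u_2$ a supersolution, and suppose that $\max(\vartheta\tilde u_1-\tilde u_2)>0$ for some $\vartheta\in(0,1)$. Let $(x_n,y_n)$ maximise $\vartheta\tilde u_1(x)-\tilde u_2(y)-n|x-y|^4$. Along a subsequence, both points converge to some $\bar x\in D$. The quartic condition excludes $x_n=y_n$. With $q_n=4n|x_n-y_n|^3>0$, the theorem on sums gives
\[
\tilde a(\tilde u_2(y_n))+\frac{\Lambda_1(y_n)^2}{2q_n}\le\vartheta\,\tilde a(\tilde u_1(x_n))+\frac{\vartheta^2\Lambda_1(x_n)^2}{2q_n}.
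\]
This is impossible for large $n$. Indeed, $\tilde u_1(x_n)>\tilde u_2(y_n)$, and either $\Lambda_1(\bar x)>0$, or $\Lambda_1\equiv0$ and $a>0$.

Hence subsolutions lie below supersolutions. This gives uniqueness and $u^*=u_*=:u$. The convergence follows from \eqref{eq:relax}.
\end{proof}

\begin{remark}
For young data and $m>4/3$, the time change $\tau\mapsto(m-1)\sqrt{2\sigma}\,(2m\tau)^{1/m}$ turns \eqref{eq:arr} into the flow $V=H^{1/2}$. A ball of radius $R$ thus disappears at the time
\[
t\sim\frac{\eps^2}{2m}\bigg(\frac{2\,(R/\eps)^{3/2}}{3(m-1)\sqrt{2\sigma(d-1)}}\bigg)^m .
\]
The relation $R\sim t^{1/2}$ of mean curvature flow is replaced by $R\sim t^{2/(3m)}$, which is $t^{1/3}$ for the mobility $(1-\phi^2)^2$.

For $m=1$ and the data \eqref{eq:tanh}, the law is $\varrho V=2\sqrt{\sigma H}$ on the time scale $\eps^{-1/2}$. If $\varrho$ is the signed distance to a sphere of radius $R$, the ball disappears at
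\[
t\sim\frac{2R^{5/2}}{15\sqrt{\sigma(d-1)\,\eps}} .
\]
\end{remark}

\section{Consequences for error control}\label{sec:err}

Let $b(s)=1-s^2$, so that $\alpha=\sqrt2$ and $\sigma/\alpha=2/3$. With $\G'=g$, the Bregman distance used in \cite{BGL} is
\[
G(\phi|\hat\phi)=\int_\Omega\G(\phi)-\G(\hat\phi)-g(\hat\phi)(\phi-\hat\phi)\,dx .
\]
Let $\varrho\in C^\infty(\Omega)$ be positive in a ball $B_R$, negative outside $\overline B_R$, and equal to the signed distance near $\partial B_R$.

\begin{theorem}\label{thm:error}
Let $0<\nu<\frac12$ and $\delta=\exp(-\eps^{-\nu})$. Let $\phi$ and $\hat\phi$ be the solutions of \eqref{eq:1}--\eqref{eq:2} with the data $\phi_0$ from \eqref{eq:tanh} and $\hat\phi_0=(1-\delta)\phi_0$. Then, for all $k$ and $N$,
\[
\|\phi_0-\hat\phi_0\|_{C^k(\Omega)}+G(\phi_0|\hat\phi_0)+G(\hat\phi_0|\phi_0)=O(\eps^N).
\]
On the other hand, for every $t>0$ with $R(t)^2:=R^2-\frac43(d-1)t>0$,
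\[
\lim_{\eps\to0}\|\phi(t)-\hat\phi(t)\|_{L^1(\Omega)}=2\,|B_R\setminus B_{R(t)}|>0 .
\]
\end{theorem}

\begin{proof}
The $C^k$ distance is $O(\eps^{-k}\delta)$. The two Bregman distances add up to
\[
\int_\Omega(g(\phi_0)-g(\hat\phi_0))(\phi_0-\hat\phi_0)\,dx=O(\delta/\eps).
\]
By Corollary \ref{cor:pin}, $\phi(t)\to\sign\varrho$ almost everywhere. The data $\hat\phi_0$ are young, because $\eps^{1/2}g(1-\delta)=O(\eps^{1/2-\nu})$. By Theorem \ref{thm:young}, $\hat\phi(t)$ tends to $1$ in $B_{R(t)}$ and to $-1$ outside its closure. Dominated convergence gives the claim.
\end{proof}

Both functions are exact solutions, so all residuals vanish, and no topological change has occurred by time $t$. Hence, for this mobility, there is no stability estimate of the type in \cite{KNS,BMO,BGL} whose constants and smallness condition are polynomial in $1/\eps$. This remains true if the perturbation is measured in any $C^k$ norm or by the Bregman distance.

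\begin{remark}
The exponent $\frac12$ marks the exact transition. If $\eps^{1/2}|\log\delta|\to0$, the datum $(1-\delta)\phi_0$ leads to mean curvature flow. If $\eps^{1/2}|\log\delta|\to\infty$, the interface does not move. If $\eps^{1/2}|\log\delta|\to2\Lambda_0\in(0,\infty)$, the datum is old with $\theta=1$, and Theorem \ref{thm:mc} gives $\sigma H=\sqrt2\,V+\frac12\Lambda_0^2V^2$.

Heuristically, the effect is visible at practical values of $\eps$. For $\delta=10^{-16}$ the coefficient $\frac12\eps g(1-\delta)^2$ in \eqref{eq:formal} is about $176\,\eps$, which exceeds $\alpha$ at $\eps=10^{-2}$.
\end{remark}

\section{Conclusion}

We have identified the sharp interface limit of the Allen-Cahn equation for the whole family of mobilities $(1-\phi^2)^m$. Mean curvature flow arises for $m<4/3$ if the data are independent of $\eps$, and for $m<1$ if they have the standard $\tanh$ profile. Beyond these thresholds the latent heat $\G'(\phi)$ stored in the bulk enters the law of motion. For the mobility $1-\phi^2$, perturbations smaller than every power of $\eps$ change the interface at order one, so the robust error control known for constant mobility cannot be extended to it.

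We have not obtained convergence rates, and for old data the law of motion is proved only for mean convex interfaces. It also remains open whether robust error estimates hold for $m\ne1$, or for $m=1$ when errors are measured in the variable $\G'(\phi)$.

\end{document}
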